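# The perverse filtration on arbitrary fibers of Hitchin fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the alternating trace of Frobenius on each graded piece of the perverse filtration of every fiber of the $GL_n$ Hitchin map. The rank and genus are arbitrary, the Higgs field may have poles or be holomorphic, and the spectral curve may be singular, reducible and non-reduced. The answer is a finite expression in Macdonald polynomials, read off from an embedded resolution of the spectral curve.

## 1. Introduction

The singular fibers of the Hitchin map govern its role in the trace formula, in mirror symmetry and in the identity $P=W$. Ivanics, Stipsicz and Szabó [ISS] determined their motivic classes for two-dimensional spaces of irregular Higgs bundles of rank 2 on $\mathbb P^1$, using Kodaira's list. No such list is available in higher dimension. In this paper we replace it by one formula, which also records the perverse filtration.

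Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $k=\mathbb F_q$, and let $L$ be a line bundle on $C$. For coprime $n,d$, let $M$ be the moduli space of stable pairs $(\mathcal E,\theta\colon\mathcal E\to\mathcal E\otimes L)$ of rank $n$ and degree $d$. We treat two cases.

- **Meromorphic case:** $\deg L>\max(0,2g-2)$. This allows poles of any order.
- **Canonical case:** $L=K_C$, $g\ge2$ and $C(k)\neq\emptyset$.

**Assumption 1.1.** The characteristic of $k$ is greater than $n^2(\deg L+1)+2$.

The space $M$ is smooth, and the Hitchin map
$$h\colon M\to A_n=\bigoplus_{i=1}^nH^0(C,L^i)$$
is proper. A point $b\in A_n$ defines a spectral curve $D_b\subset\operatorname{Tot}(L)$ of arithmetic genus $g_n=1+n(g-1)+\binom n2\deg L$. Put
$$P_i={}^p\mathcal H^{i+\dim A_n}(Rh_*\overline{\mathbb Q}_\ell)[-\dim A_n].$$
The stalks of the $P_i$ are the graded pieces of the perverse filtration on the fibers. For $b\in A_n(k)$ define
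$$\Pi_b(t)=\sum_i(-t)^i\operatorname{tr}(\mathrm{Frob}_b,P_i)=\sum_{i,j}(-1)^jt^i\operatorname{tr}\big(\mathrm{Frob},\mathrm{Gr}^P_iH^j(h^{-1}(b)_{\bar k})\big).$$
In particular $\Pi_b(1)=\#h^{-1}(b)(k)$.

**Main Theorem 1.2.** *In both cases and for every $b$, the polynomial $\Pi_b(t)$ is given by an explicit sum over colorings by partitions of the resolution graph of $D_b$.*

The formula is stated in Section 2. For equal parabolic weights and regular semisimple polar parts, the fibers in [ISS] belong to the case $g=0$, $n=\deg L=2$.

### 1.1. Consequences

The formula shows that $\Pi_b$ is independent of $d$. It depends only on the weighted resolution graph, the Frobenius action on that graph, and the zeta functions of the components.

Over $\mathbb C$ it gives the weight polynomial of every perverse graded piece of every Hitchin fiber. At the single point $b=0$ it specializes to the formulas conjectured by Hausel and Rodriguez-Villegas [HRV] and by Chuang, Diaconescu and Pan [CDP].

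We obtain classes of virtual Frobenius modules. We do not claim an identity in the Grothendieck ring of varieties, or individual Betti numbers of fibers whose cohomology is not pure.

### 1.2. Earlier work

The supports of the $P_i$ were studied in [Ngô, CL, dCHM]. For reduced spectral curves, [MY, MS, MSV] express their stalks through Hilbert schemes of points. The case $b=0$, $t=1$ follows from work of Schiffmann, Mellit, and Mozgovoy and O'Gorman [Sch, Me2, MO]. Local lattice counts for plane branches are computed in [KT, Ob], and thickened nodes are studied in [HJO]. Zhao [Zh] proved a Macdonald formula relating stable pairs to the perverse filtration over whole linear systems on del Pezzo surfaces. Our argument proves, by a different method, a version of that formula for $\operatorname{Tot}(L)$ in the Grothendieck group of sheaves, and evaluates it at every point.

Several ideas are borrowed. The approach through stable pairs and colored link invariants was proposed in [CDP, DHS]. Induction on blow-ups was used for Euler characteristics by Maulik [Ma], and our torsion pair on a blow-up is that of [NY]. The vertex and edge factors are those of refined Chern–Simons theory [AS]. Identifying unknown local factors through a Cauchy identity is Mellit's idea [Me3]. The final uniqueness argument imitates the characterization of Kazhdan–Lusztig polynomials. Springer theory is used to remove a pole in [HMMS].

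Section 2 states the results and Section 3 collects background. Sections 4 and 5 count certain chains of sheaves on a surface and show that the count is given by our formula. Section 6 bounds the weights in this count, and Section 7 proves that it is Verdier self-dual. These properties identify it with $\Pi_b$, in Section 8 for the meromorphic case and in Section 9 for the canonical case.

## 2. The precise versions of the Main Theorem

### 2.1. The invariant of a resolution graph

Let $\tilde H_\lambda[X]=\tilde H_\lambda[X;z,w]$ be the modified Macdonald polynomials, in plethystic notation. A cell of $\lambda$ has a column index $i\ge0$, a row index $j\ge 0$, an arm length $a$ and a leg length $l$. With sums and products over cells, put
$$B_\lambda=\sum z^iw^j,\qquad \tau_\lambda=\prod(-z^iw^j),\qquad N_\lambda(u)=\prod(z^a-uw^{l+1})(z^{a+1}-u^{-1}w^l),$$
$$N=(z-1)(1-w),\qquad \mathsf S_{\lambda\mu}=\tau_\lambda^{-1}\tilde H_\lambda[-1-NB_\mu].$$
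The matrix $\mathsf S$ is symmetric. The operation $\psi_m$ raises all variables to the $m$-th power.

Let $D$ be an effective projective divisor on a smooth quasi-projective surface $S$ over $k$. Write $k_m=\mathbb F_{q^m}$, and let $\sigma$ be the Frobenius. A *resolution* is a sequence $\pi\colon S'\to S$ of blow-ups of closed points over $D$ with two properties: $\pi^{-1}(D)$ has simple normal crossings over $\bar k$, and no power of $\sigma$ exchanges the two branches at a node.

Let $\Gamma$ be the geometric dual graph. For a vertex $v$ with component $D_v$, let

- $g_v$ be its genus, and $\kappa_v=-K_{S'}\cdot D_v$;
- $n_v$ be its multiplicity in $\pi^*D$;
- $d_v$ be the length of its $\sigma$-orbit.

Define $d_e$ for edges in the same way. Take variables $x_v,\alpha_{v,1},\dots,\alpha_{v,g_v}$ depending only on the orbit of $v$, and set
$$\Omega_v(\lambda)=x_v^{|\lambda|}\,\tau_\lambda^{\kappa_v}\,\frac{\prod_iN_\lambda(\alpha_{v,i})}{N_\lambda(1)},$$
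$$\mathcal Z^{(m)}=\sum_{(\lambda_v)}\ \prod_{v\bmod\sigma^m}\psi_{\operatorname{lcm}(m,d_v)}\Omega_v(\lambda_v)\prod_{e=vv'\bmod\sigma^m}\psi_{\operatorname{lcm}(m,d_e)}\mathsf S_{\lambda_v\lambda_{v'}}.$$
The sum is over $\sigma^m$-invariant colorings of the vertices by partitions. With $\mu(m)$ the Möbius function, define
$$\mathbb H_\Gamma(z,w,\alpha)=(-1)^{\sum_{v\bmod\sigma}n_v\kappa_v}\;N\cdot\Big[\prod_vx_v^{n_v}\Big]\sum_{m\ge1}\frac{\mu(m)}m\log\mathcal Z^{(m)}.$$
The bracket extracts a coefficient, so only finitely many colorings contribute. If $\sigma$ acts trivially on $\Gamma$, the last sum is simply the plethystic logarithm
$$\operatorname{Log}\sum_{(\lambda_v)}\prod_v\Omega_v(\lambda_v)\prod_{e=vv'}\mathsf S_{\lambda_v\lambda_{v'}}.$$

We specialize the $\alpha_{v,i}$ to numbers such that $\alpha_{v,i}^{d_v}$ and $(q/\alpha_{v,i})^{d_v}$ are the Frobenius eigenvalues on $H^1$ of $D_v$ over $k_{d_v}$.

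### 2.2. Statement of results

**Theorem 2.1 (meromorphic case).** *For every $b\in A_n(k)$ and every resolution of $D_b\subset\operatorname{Tot}(L)$,*
$$\Pi_b(t)=(qt)^{g_n}\,\mathbb H_\Gamma\Big(\frac1{qt},\,t,\,\alpha\Big).\tag{2.1}$$

**Theorem 2.2 (canonical case).** *Formula (2.1) also holds for $L=K_C$.*

**Corollary 2.3.** *For a Hitchin fibration of either kind over $\mathbb C$, and every $b$,*
$$\sum_{i,j,c}(-1)^j\dim\mathrm{Gr}^W_c\mathrm{Gr}^P_iH^j(h^{-1}(b))\,y^ct^i=(y^2t)^{g_n}\,\mathbb H_\Gamma\Big(\frac1{y^2t},\,t,\,y\Big),$$
*where $\sigma$ is trivial and all $\alpha_{v,i}$ equal $y$.*

*Proof.* Spread out, and specialize to a finite field over which $\Gamma$ is split. Formula (2.1) over all extensions is an identity of virtual Frobenius modules. Take dimensions in each weight. ∎

For $b=0$ the graph has one vertex, and $H^*(h^{-1}(0))=H^*(M)$ is pure. This gives the perverse Poincaré polynomial predicted in [CDP]. By $P=W$ [MaS, HMMS], it also gives the mixed Hodge polynomial predicted in [HRV].

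**Example 2.4.** Let $g=0$ and $n=\deg L=2$, and let $D_b$ consist of two sections meeting transversally. Since $\mathsf S_{(1)(1)}=1+N$, we get $\mathbb H_\Gamma=2+N$ and $\Pi_b=1+(q-1)t+qt^2$. The value $2q$ at $t=1$ is the count of the $I_2$ fiber in [ISS].

**Example 2.5.** Let $D_b=2C_1+C_2$, where $C_1,C_2$ are sections meeting transversally at $e=\deg L$ rational points. Write $\Omega_\lambda=\Omega_v(\lambda)|_{x_v=1}$ and $c_\lambda=(1+NB_\lambda)^e-1$. Then
$$\mathbb H_\Gamma=(-1)^eN\,\Omega_{1}\big(\Omega_2c_2+\Omega_{11}c_{11}-\Omega_1^2c_1\big).$$
For $g=0$ and $e=1$ this gives $\Pi_b=1+qt+qt^2$.

## 3. Preparatory material

### 3.1. Macdonald polynomials

Put $N_r=\psi_rN$ and $\operatorname{Exp}=\exp\sum_r\psi_r/r$. We use the Hall pairing modified so that $\langle p_r,p_r\rangle=rN_r$. The following facts are standard; see [GHT, Me1].
$$\operatorname{Exp}(XY/N)=\sum_\lambda\frac{\tilde H_\lambda[X]\tilde H_\lambda[Y]}{N_\lambda(1)},\qquad\langle\tilde H_\lambda,\tilde H_\mu\rangle=\delta_{\lambda\mu}N_\lambda(1),\tag{3.1}$$
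$$\tilde H_\lambda[1-u]=\operatorname{Exp}(-uB_\lambda),\qquad \mathsf S_{\lambda\mu}=\langle\tilde H_\lambda[X+1],\tilde H_\mu[X+1]\rangle.\tag{3.2}$$
The operator $\mathsf D_0F=[u^0]\,F[X-N/u]\operatorname{Exp}(-uX)$ has eigenvalue $1+NB_\lambda$ on $\tilde H_\lambda$. With $n(\lambda')=\sum_j\binom{\lambda_j}2$, we have
$$z^{-n(\lambda')}\tilde H_\lambda\equiv s_{\lambda'}\pmod{(z^{-1},w)}.\tag{3.3}$$
Exchanging $z$ and $w$ has the same effect on $\tilde H_\lambda$, $B_\lambda$, $\tau_\lambda$ and $N_\lambda(u)$ as transposing $\lambda$. Hence $\mathbb H_\Gamma$ is symmetric in $z,w$.

Let $R=\mathbb Q[z^{\pm1},w^{\pm1},\alpha^{\pm1}]$.

**Theorem 3.1** (Mellit [Me1]). *For $j\in\mathbb Z$ and any finite sets of variables $\alpha_i$ and alphabets $X_s$,*
$$\sum_\lambda x^{|\lambda|}\tau_\lambda^j\,\frac{\prod_iN_\lambda(\alpha_i)}{N_\lambda(1)}\prod_s\tilde H_\lambda[X_s]=\operatorname{Exp}(a/N),$$
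*where the series $a$ has coefficients in $R$.*

The case $j=0$ is the main theorem of [Me1]. The other cases follow from the admissibility of $\nabla^{\pm1}$, Corollaries 6.3 and 6.4 there.

### 3.2. The Grothendieck group of the Hitchin base

From now on $L$ is as in the meromorphic case. Put $\kappa=\deg L-2g+2>0$. On $\operatorname{Tot}(L)$, spectral curves of ranks $n,n'$ have intersection number $nn'\deg L$. Moreover
$$K\cdot D_b=-n\kappa,\qquad\dim A_n=g_n-1+n\kappa.$$

Let $K(A_n)$ be the rational Grothendieck group of mixed $\ell$-adic complexes on $A_n$. A class is determined by its trace functions over all $k_m$. We write $q$ for the class of $\overline{\mathbb Q}_\ell(-1)$, and $\mathbf D$ for Verdier duality.

Multiplication of polynomials gives finite maps $A_n\times A_{n'}\to A_{n+n'}$, so $\prod_nK(A_n)$ is a ring under convolution. It has Adams operations, with trace functions
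$$(\psi_mF)(b)=\sum_{b'\in A_n(k_m),\ \operatorname{Nm}b'=b}F(b').\tag{3.4}$$
Explicitly, $\psi_mF$ is the sum of the $\mathfrak S_m$-multiplicity complexes of the $m$-th convolution power of $F$, weighted by the character values of an $m$-cycle. Thus $\mathbf D$ commutes with convolution and with $\psi_m$.

### 3.3. The Severi inequality

Let $\tilde g(b)$ be the sum of the geometric genera of the distinct geometric components of $D_b$.

**Lemma 3.2.** *If $Z\subset A_n$ is irreducible, then $g_n-\tilde g(b)\le\operatorname{codim}Z$ for general $b\in Z$.*

*Proof.* Work over $\bar k$. Suppose first that the generic curve is geometrically integral. Its normalization $\tilde D$ over the function field of $Z$ is smooth, by Assumption 1.1 and Tate's theorem [Ta] that genus change does not occur in genus less than $(\operatorname{char}k-1)/2$.

The partial derivatives of the equation of a reduced hypersurface lie in its conductor. Differentiating the spectral equation along $Z$ therefore embeds the generic tangent space of $Z$ into $H^0(\tilde D,\omega_{\tilde D}\otimes K_{\operatorname{Tot}(L)}^{-1})$. So $\dim Z\le\tilde g-1+n\kappa$.

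In general, pass to a finite cover of $Z$ on which $b=\prod b_j^{m_j}$, with geometrically integral factors of ranks $n_j$. Then
$$\dim Z\le\sum_j(\tilde g(b_j)-1+n_j\kappa)\le\tilde g(b)-1+n\kappa.\qquad∎$$

## 4. Chains of sheaves and blow-ups

Let $S,D$ be as in Section 2.1, and put $K=K_S$. A *pure sheaf* will mean a pure one-dimensional sheaf with support in that of $D$, or zero. If its support cycle is $\beta$, its weight is
$$\operatorname{wt}(F)=q^{1-p_a(\beta)}x^\beta t^{\chi(F)}.$$
We compute modulo monomials that do not divide $x^D$.

**Definition 4.1.** A *chain* is a sequence $\mathcal O_S\to G_0\to G_1\to\cdots$ of maps with zero-dimensional cokernels, where the $G_j$ are pure and almost all zero. Put $F_j=G_j\otimes K^{-j}$ and
$$\mathcal C=\sum_{\text{chains}}\ \prod_j\operatorname{wt}(F_j).$$

Chains are the torus-fixed stable pairs on $\operatorname{Tot}(K)$. The cycles of the $G_j$ satisfy $\beta_0\ge\beta_1\ge\cdots$, and $G_j$ contains $\mathcal O_{\beta_j}$ with some finite colength $l_j$. Thus
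$$\operatorname{wt}(F_j)=(qt)^{1-p_a(\beta_j)}\,t^{\,l_j-jK\cdot\beta_j}\,x^{\beta_j}.\tag{4.1}$$

A *sign rule* $\epsilon$ consists, for each $m$, of a homomorphism from the group of $k_m$-rational divisors supported on $D$ to $\{\pm1\}$. Let $\mathcal C^{(m)}$ be the series $\mathcal C$ over $k_m$, after the substitutions $t\mapsto t^m$ and $x^\gamma\mapsto\epsilon(\gamma)x^{\operatorname{Nm}\gamma}$. Put
$$\Lambda_\epsilon(S,D)=\epsilon(D)\,[x^D]\sum_m\frac{\mu(m)}m\log\mathcal C^{(m)}.$$
Call two rules *equivalent* if their ratio takes the same value on $\gamma$ and on $\operatorname{Nm}\gamma$. Equivalent rules give the same $\Lambda$.

### 4.1. Two counting identities

For a class $\mathcal T$ of pure sheaves and a sheaf $G$, put
$$Z_{\mathcal T}(G)=\sum_{F\in\mathcal T}\frac{|\operatorname{Hom}(G,F)|}{|\operatorname{Aut}F|}\operatorname{wt}(F),\qquad Z_{\mathcal T}=Z_{\mathcal T}(0).$$
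In every class used below, the Euler characteristics of quotients are bounded below. So these are Laurent series in $t$ with finite coefficients.

For fixed $F',F''$, the groupoid of extensions $0\to F'\to F\to F''\to0$ has mass $|\operatorname{Ext}^1(F'',F')|/|\operatorname{Hom}(F'',F')|$. By Riemann–Roch and Serre duality, this mass times $\operatorname{wt}(F)$ is
$$\operatorname{wt}(F')\operatorname{wt}(F'')\,|\operatorname{Hom}(F'\otimes K^{-1},F'')|.\tag{4.2}$$
Suppose that $\operatorname{Hom}(F',F'')=\operatorname{Hom}(F'\otimes K^{-1},F'')=0$ for all $F'\in\mathcal T'$ and $F''\in\mathcal T''$. Then the class $\mathcal T$ of such extensions satisfies
$$Z_{\mathcal T}=Z_{\mathcal T'}Z_{\mathcal T''}.\tag{4.3}$$
This applies to Harder–Narasimhan filtrations when $K$ has degree $\le0$ on all components of $D$.

**Lemma 4.2.** *Suppose $\mathcal T$ is closed under extensions and pure quotients, and contains the $F_j$ of all chains of total cycle $\le D$. Then $Z_{\mathcal T}(\mathcal O_S)=\mathcal C\cdot Z_{\mathcal T}$.*

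*Proof.* Given a map $\mathcal O_S\to F$, let $F_0$ be the saturation of its image. Since $F_0\in\mathcal T$, we have $F\in\mathcal T$ exactly when $F/F_0\in\mathcal T$. The pair $\mathcal O_S\to F_0$ has no automorphisms. So (4.2) gives
$$Z_{\mathcal T}(\mathcal O_S)=\sum_{\mathcal O_S\to F_0}\operatorname{wt}(F_0)\,Z_{\mathcal T}(F_0\otimes K^{-1}),$$
summed over maps with zero-dimensional cokernel. Repeat with $F_0\otimes K^{-1}$ in place of $\mathcal O_S$, and continue until the zero sheaf is reached. ∎

**Lemma 4.3.** *Suppose that $S$ is affine over $C$, that $D$ has degree $n$ over $C$, and that $K$ has degree $\le0$ on all components of $D$. If $(1-t)(1-qt)\Lambda_\epsilon(S,D)$ is a Laurent polynomial, then its value at $t=1$ is*
$$q^{1-p_a(D)}\,\#\{\text{stable sheaves with cycle }D\text{ and Euler characteristic }\chi\}$$
*for every $\chi$ coprime to $n$. Here the slope is $\chi$ divided by the rank over $C$.*

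*Proof.* Apply Lemma 4.2 to the sheaves whose Harder–Narasimhan slopes all exceed a constant $c_0\ll0$. Cut the filtration at $c_1\gg0$. The upper part has $H^1=0$, so it contributes the factor $q^\chi$ to $|H^0|$. The lower part contributes only finitely many powers of $t$.

By (4.3), for large $\chi$ the coefficient of $t^\chi$ in $\Lambda_\epsilon$ is therefore $(q^\chi-1)b_\chi$. Here $b_\chi$ is the corresponding coefficient formed from the series of semistable sheaves of slope $\chi/n$.

Twisting by a line bundle of degree one on $C$ shows that $b_\chi$ is periodic. The hypothesis then forces it to be constant, and the value at $t=1$ is $(q-1)b_\chi$. For $\chi$ coprime to $n$, no smaller cycle has slope $\chi/n$. So $b_\chi$ counts stable sheaves, each with weight $q^{1-p_a(D)}/(q-1)$. ∎

### 4.2. Invariance under blow-up

**Proposition 4.4.** *Let $\pi\colon S'\to S$ be the blow-up of a closed point of $D$. For any sign rule on $S'$ and the induced rule on $S$, we have $\Lambda_\epsilon(S',\pi^*D)=\Lambda_\epsilon(S,D)$.*

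*Proof.* Let $E$ be the exceptional curve. Call $F$ *generated* if $\pi^*\pi_*F\to F$ is onto. Generated sheaves have $R^1\pi_*=0$. They are closed under quotients, under extensions and under tensoring by $K_{S'}^{-1}$.

Choose $H$ sufficiently ample on $S$. Define $\mathcal T$ on $S$ by $H^1(F\otimes H)=0$, and $\mathcal T'$ on $S'$ by $H^1(F\otimes\pi^*H)=0$. Lemma 4.2 applies to both. Indeed, each $F_j$ contains with finite colength one of finitely many sheaves $\mathcal O_\beta\otimes K^{-j}$, and on $S'$ these are generated.

For $F\in\mathcal T'$, let $T$ be the image of $\pi^*\pi_*F$. Let $T_0\subset T$ be the largest generated subsheaf supported on $E$. The three subquotients belong to the following classes:

1. $T_0$ is generated and supported on $E$;
2. $T/T_0$ is generated, lies in $\mathcal T'$, and has pure direct image;
3. $F/T$ has $R\pi_*=0$.

Conversely, every such iterated extension lies in $\mathcal T'$. The vanishing required for (4.3) holds between these classes, and $h^0$ is additive along the filtration.

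So both $Z_{\mathcal T'}(\mathcal O)$ and $Z_{\mathcal T'}$ split into three factors. Taking their ratio gives $\mathcal C_{S'}=\mathcal C_E\,\mathcal C_2$, where $\mathcal C_E$ involves only cycles on $E$ and $\mathcal C_2$ comes from class 2.

A pure sheaf $G$ on $S$ has a two-term locally free resolution. Hence $\pi^*G$ is pure, its cycle is the pullback of that of $G$, and $R\pi_*\pi^*G=G$. A sheaf of class 2 is a quotient of the pullback of its direct image. Its cycle is thus $\pi^*\beta-E'$ with $E'$ effective and exceptional, and $E'=0$ exactly for the sheaves $\pi^*G$ with $G\in\mathcal T$.

The monomials with $E'\ne0$ form an ideal among these monomials, and $\mathcal C_2\equiv\mathcal C_S$ modulo this ideal. Therefore $[x^{\pi^*\beta}]\log\mathcal C_{S'}=[x^\beta]\log\mathcal C_S$, and $\log \mathcal C_E$ involves only exceptional cycles. The same holds over every $k_m$, and the norm of $\pi^*\beta-E'$ is a pullback only if $E'=0$. ∎

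## 5. Chains on curves with normal crossings

In this section $z=1/(qt)$ and $w=t$. On a resolution, the *orbit rule* assigns to a $k_m$-divisor $\sum\gamma_vD_v$ the sign $(-1)^{\sum_{v\bmod\sigma^m}\gamma_v\kappa_v}$.

**Proposition 5.1.** *For the orbit rule on a resolution, $\mathcal C^{(m)}=\mathcal Z^{(m)}$. Consequently $N\Lambda_\epsilon(S,D)=\mathbb H_\Gamma$ for any rule $\epsilon$ on $S$ equivalent to the one induced by the orbit rule.*

### 5.1. Reduction to two local factors

Fixing $\beta_0\ge\beta_1\ge\cdots$ amounts to coloring each component by the partition formed by its multiplicities. A chain is then a collection of compatible overmodules of the $\mathcal O_{\beta_j}$, chosen independently at finitely many closed points.

Let $c_\lambda$ and $c_{\lambda\mu}$ be the generating series of these local choices by total colength, at a smooth rational point and at a split node. They lie in $1+t\mathbb Z[[t]]$ and depend only on the field and the colors. Write $\lambda\cdot\mu=\sum\lambda_j\mu_j$. By (4.1), a node contributes
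$$s_{\lambda\mu}=z^{\lambda\cdot\mu}\frac{c_{\lambda\mu}}{c_\lambda c_\mu}.$$
A geometrically irreducible component contributes, sign included,
$$x_v^{|\lambda|}\tau_\lambda^{\kappa_v}\,z^{(g_v-1)\lambda\cdot\lambda}\prod_{p\in D_v}c_\lambda(k(p);t^{\deg p}).\tag{5.1}$$
Let $x_v^{|\lambda|}v_\lambda$ be this factor for a $(-2)$-curve. We determine $v_\lambda$ and $s_{\lambda\mu}$ from three configurations in which all stable sheaves are rigid.

### 5.2. Rigid configurations

**Lemma 5.2.** *Consider a tree of $(-2)$-curves defined over $k$. Let $\mathfrak B$ be a set of effective divisors on it, closed under taking smaller effective divisors, whose nonzero members satisfy $\beta^2\le-2$. Modulo monomials outside $\mathfrak B$,*
$$\mathcal C=\operatorname{Exp}\Big(\frac1N\sum_{\beta^2=-2}x^\beta\Big).$$

*Proof.* Choose positive real numbers $h_v$ that are linearly independent over $\mathbb Q$. For an integer vector $a$, use the slope $\mu_a=(\chi+a\cdot\beta)/(h\cdot\beta)$. Sheaves of the same nonzero slope have proportional cycles.

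Suppose $F,F'$ are geometrically stable with the same $(\beta,\chi)$. Then $\chi(F,F')=-\beta^2\ge2$, while $\operatorname{Hom}$ and $\operatorname{Ext}^2$ have dimension at most one. So $\beta^2=-2$, $F\cong F'$ and $\operatorname{Ext}^1(F,F)=0$. Hence the semistable sheaves of a given nonzero slope are the direct sums of copies of at most one stable sheaf, which is defined over $k$. Their series is
$$\sum_j\frac{q^{j^2}(x^\beta t^\chi)^j}{|GL_j(k)|}=\operatorname{Exp}\Big(\frac{q\,x^\beta t^\chi}{q-1}\Big).$$

Let $\mathcal T$ consist of the sheaves with all $\mu_0$-slopes positive. Every nonzero $\mathcal O_\beta$ has $\chi>0$, so $\mathcal T$ contains all the $F_j$. For the same reason, a sheaf with negative slopes has no sections. By duality, $H^1=0$ on $\mathcal T$. Lemma 4.2 now gives
$$\mathcal C=\operatorname{Exp}\Big(\sum_{F\text{ stable},\ \chi>0}q\,\frac{q^\chi-1}{q-1}\,x^\beta t^\chi\Big).$$
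It remains to show that a stable sheaf exists whenever $\beta^2=-2$ and $\chi>0$.

For $\chi=1$ this follows from (4.1), which shows that the coefficient of $x^\beta t$ in $\mathcal C$ is $q$.

In general $\beta$ is primitive, so we can choose $a$ with $1+a\cdot\beta=\chi$. The class $\mathcal T'$ of sheaves with $\mu_a$-slopes greater than $c\ll0$ contains $\mathcal T$. By (4.3), $Z_{\mathcal T'}/Z_{\mathcal T}$ involves only nonpositive powers of $t$. So $x^\beta t$ occurs in $\log Z_{\mathcal T'}$, and there is a $\mu_a$-stable sheaf of class $(\beta,1)$. Twist it by a line bundle of multidegree $a$ on the divisor $\beta$. ∎

### 5.3. Proof of Proposition 5.1

The trees used below are obtained by blowing up the Hirzebruch surface $\mathbb F_2$, starting from its negative section and at most three fibers.

To a component of color $\lambda$ attach a *leg*, that is, a string of $r$ curves of self-intersection $-2$, with variables $u_1,\dots,u_r$. Take $r$ large. Let $\Psi_\lambda$ be
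$$\sum_{\mu^1,\dots,\mu^r}s_{\lambda\mu^1}s_{\mu^1\mu^2}\cdots s_{\mu^{r-1}\mu^r}\prod_iv_{\mu^i}u_i^{|\mu^i|},$$
divided by the same sum for $\lambda=\emptyset$. Regard it as a function of the alphabet $X=1+u_1+u_1u_2+\cdots+u_1\cdots u_r$.

Put $\mu^0=\lambda$ and $\mu^{r+1}=\emptyset$. A term of the sum starts with $qt$ raised to the power
$$\tfrac12\Big(\sum_i\|\mu^{i-1}-\mu^i\|^2-\lambda\cdot\lambda\Big)\ \ge\ -n(\lambda').$$
Equality holds exactly when each $\mu^{i-1}/\mu^i$ is a vertical strip. Therefore
$$\Psi_\lambda=z^{n(\lambda')}\big(s_{\lambda'}[X]+O(t)\big).\tag{5.2}$$

**A central $(-2)$-curve with two legs.** The divisors of square $-2$ that contain the center have generating function $xXY$. Lemma 5.2 gives
$$\sum_\lambda x^{|\lambda|}v_\lambda\Psi_\lambda[X]\Psi_\lambda[Y]=\operatorname{Exp}(xXY/N).\tag{5.3}$$
In degree $j$, the tensor rank of the right side is the number of partitions of $j$. So the $\Psi_\lambda$ with $|\lambda|=j$ form a basis of the symmetric functions of degree $j$, with dual basis $v_\lambda\Psi_\lambda$. Setting the $u_i$ to zero gives $\Psi_\lambda[1]=1$.

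**The same, with one more $(-2)$-curve meeting the center.** Let $\mathfrak B$ consist of the divisors with multiplicity at most one on the new curve. Suppose this multiplicity is one, the center has multiplicity $j$, and the successive drops of multiplicity along the legs are $\nu_i$ and $\nu_i'$. Then $\sum\nu_i=\sum\nu_i'=j$, and
$$\beta^2=-2+2j-\sum\nu_i^2-\sum\nu_i'^2\le-2.$$
Equality holds exactly when all drops are 0 or 1. Since $v_{(1)}=1/N$ by (5.3), Lemma 5.2 gives
$$\sum_\lambda x^{|\lambda|}s_{\lambda,(1)}v_\lambda\Psi_\lambda[X]\Psi_\lambda[Y]=\operatorname{Exp}(xXY/N)\sum_jx^je_j[X]e_j[Y]=\mathsf D_0\operatorname{Exp}(xXY/N).$$
So the $\Psi_\lambda$ are eigenvectors of $\mathsf D_0$. Its eigenvalues remain distinct after our specialization, because $B_\lambda(1/(qt),t)$ determines the lengths of the diagonals of $\lambda$. Comparing (5.2) with (3.3), we obtain $\Psi_\lambda=\tilde H_\lambda$. Hence $v_\lambda=1/N_\lambda(1)$.

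**Two adjacent centers with one leg each.** Lemma 5.2 gives
$$\sum_{\lambda,\mu}x^{|\lambda|}y^{|\mu|}s_{\lambda\mu}\frac{\tilde H_\lambda[X]\tilde H_\mu[Y]}{N_\lambda(1)N_\mu(1)}=\operatorname{Exp}\Big(\frac{xX+yY+xyXY}N\Big).$$
By (3.1) and (3.2), $s_{\lambda\mu}=\langle\tilde H_\lambda[X+1],\tilde H_\mu[X+1]\rangle=\mathsf S_{\lambda\mu}$.

Finally, the identity $v_\lambda=1/N_\lambda(1)$ says that
$$\prod_{p\in\mathbb P^1}c_\lambda(k(p);t^{\deg p})=\prod_{\text{cells}}\zeta_{\mathbb P^1}(q^at^{a+l+1})$$
over every $k_m$. Induction on the power of $t$ yields $c_\lambda=\prod(1-q^at^{a+l+1})^{-1}$. So the Euler product in (5.1) is $\prod\zeta_{D_v}(q^at^{a+l+1})$, and (5.1) equals $\Omega_v(\lambda)$.

A component or node defined over an extension of degree $f$ contributes the same factor computed over that extension, which is its image under $\psi_f$. This proves $\mathcal C^{(m)}=\mathcal Z^{(m)}$. The second assertion follows from Proposition 4.4. ∎

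### 5.4. Comparison of signs

Let $\sigma$ permute a finite set, and let $c$ be an invariant integer function on this set. For a $\sigma^m$-invariant integer function $\gamma$, put
$$\eta_c(\gamma)=\prod_O(-1)^{(|O|-1)c_O\gamma_O},$$
where $O$ runs over the $\sigma^m$-orbits.

Suppose $m$ is prime, and compare $\eta_c(\gamma)$ with $\eta_c(\operatorname{Nm}\gamma)$, the latter taken over $\sigma$-orbits. A $\sigma$-orbit of length $f$ prime to $m$ contributes equally to both. If $m\mid f$, the exponents differ by $(f/m)(m-1)c_O$ times the sum of the $m$ values of $\gamma$ on the orbit. Hence
$$\frac{\eta_c(\operatorname{Nm}\gamma)}{\eta_c(\gamma)}=\begin{cases}1&m\text{ odd},\\ (-1)^{\frac12\sum_vc_v\rho_v^2},\quad\rho=\gamma-\sigma\gamma,&m=2.\end{cases}\tag{5.4}$$

The orbit rule equals $(-1)^{K\cdot\gamma}\eta_c(\gamma)$ with $c_v=\kappa_v$. For this $c$, the sign in (5.4) is $(-1)^{\rho^2/2}$, where $\rho^2$ is the self-intersection number. Indeed, $\kappa_v\equiv D_v^2\pmod 2$, and the vertices and edges contributing to $\rho^2$ come in orbits of even length.

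On $\operatorname{Tot}(L)$, intersection numbers depend only on ranks, so $\rho^2=0$. Passing through a tower of extensions of prime degree gives the following.

**Lemma 5.3.** *On $\operatorname{Tot}(L)$, the rule induced by the orbit rule is equivalent to $\gamma\mapsto(-1)^{K\cdot\gamma}$.*

## 6. Polynomiality and a bound on weights

Blow up all nodes of a resolution once more. Each edge now joins an old vertex to a new one. A new vertex has two edges, both fixed by its stabilizer. By Proposition 5.1 and Lemma 5.3, it suffices to prove Theorem 2.1 for such graphs.

**Proposition 6.1.** *For such $\Gamma$, the function $\mathbb H_\Gamma$ lies in $R$. It is divisible by*
$$J=\prod_{v\bmod\sigma}\prod_i\psi_{d_v}\big((1-\alpha_{v,i}w)(1-\alpha_{v,i}^{-1}z^{-1})\big).$$

*Proof.* We adapt the graph expansion of [Me1] to the action of $\sigma$. For an edge $e$ from an old vertex $v$ to a new vertex $v'$, identity (3.1) gives
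$$\mathsf S_{\lambda_v\lambda_{v'}}=\Big\langle\operatorname{Exp}\big(-X_e(B_{\lambda_v}+1/N)\big),\ \tau_{\lambda_{v'}}^{-1}\tilde H_{\lambda_{v'}}[X'_e]\Big\rangle,$$
where the alphabet $X_e$ is paired with $X_e'$. Attach each of the two factors to its vertex, and sum over the color of that vertex. By Theorem 3.1 and (3.2), the result is $\operatorname{Exp}(a_v/N)$, where $a_v$ has coefficients in $R$. At an old vertex it depends only on the sum of the adjacent alphabets.

Put $f_r=\sum_{\sigma^rv=v}\psi_ra_v$. This is a series in $p_{e,s}=p_s[X_e]$ and $p'_{e,s}=p_s[X_e']$. We set these variables to zero unless $\sigma^se=e$. Then $\mathcal Z^{(m)}$ is obtained from
$$\exp\Big(m\sum_{m\mid r}\frac{f_r}{rN_r}\Big)$$
by identifying variables along $\sigma^m$-orbits and contracting $p_{e,s}$ with $p'_{e,s}$, with weight $sN_s/\operatorname{lcm}(m,d_e)$.

By Wick's formula, $\log\mathcal Z^{(m)}$ is a sum over connected diagrams, finitely many in each $x$-degree. Vertices of a diagram carry labels $r$, edges carry labels $s$, and $r\mid s$ at each incidence. The weight of a diagram is an element of $R[x]$ times $\prod N_s/\prod N_r$.

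If a diagram has a cycle, its vertices can be assigned distinct incident edges. Its weight therefore has no denominator.

The sum over trees is $m$ times the value of
$$\sum_{m\mid r}\frac{f_r}{rN_r}-\sum_{m\mid s}\sum_e\frac{p_{e,s}p'_{e,s}}{sN_s}$$
at its unique formal critical point. By uniqueness this point is $\sigma$-invariant, so we may identify variables along $\sigma$-orbits. The critical value is then the sum of those trees for $m=1$ whose labels are all divisible by $m$.

Summing against $\mu(m)/m$ leaves the trees whose vertex labels have greatest common divisor 1. Rooting such a tree at any vertex, with label $r$, shows that its denominator divides $N_r$. So the denominator divides $N$. This proves $\mathbb H_\Gamma\in R$.

A nonempty partition has a cell with $a=l=0$. So every term of $\mathcal Z^{(m)}$ involving $x_v$ is divisible, over $\mathbb Q(z,w)$, by the factor of $J$ belonging to $v$. Since all $n_v$ are positive, $J$ divides $\mathbb H_\Gamma$ over $\mathbb Q(z,w)$. By Gauss's lemma it does so in $R$. ∎

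To separate weights, put
$$\mathbb H(y,t)=\mathbb H_\Gamma\big(1/(qy^2t),\,t,\,y\alpha\big)\in\mathbb C[y^{\pm1},t^{\pm1}].$$
Replacing $k$ by $k_j$, with $j\equiv1$ modulo the order of $\sigma$ on $\Gamma$, preserves $\Gamma$ and $\sigma$ and raises $q,\alpha$ to the $j$-th power. So the coefficient of $t^i$ in the specialized $\mathbb H_\Gamma$ is an exponential sum in $j$. The values of an exponential sum on an arithmetic progression determine its part of each absolute value on that progression. The part of absolute value $q^{cj/2}$, evaluated at $j=1$, is the coefficient of $y^ct^i$ in $\mathbb H(y,t)$.

**Lemma 6.2.** *Suppose $K_S$ has degree $\le0$ on all components of $D$. Then every monomial $y^ct^i$ of $\mathbb H(y,t)$ satisfies $c-i\le-\sum_vg_v$.*

*Proof.* Let $\deg_s$ be the maximum of $c-si$ over the monomials of a Laurent polynomial. It is additive on products.

A chain on $S$ with given cycles $\beta_j$ is determined by the ideals $\mathcal Hom(G_j,\mathcal O_{\beta_j})\subset\mathcal O_{\beta_j}$, which have colengths $l_j$. The punctual Hilbert scheme of length $l$ on a smooth surface has dimension $l-1$. So these chains form a family of dimension at most $\sum l_j$.

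By (4.1), the coefficient of $t^i$ in $\mathcal C$ is therefore $O(q^i)$ as the field grows. The same holds for $N\Lambda_\epsilon$. Thus $\deg_2\mathbb H\le0$. The symmetry $z\leftrightarrow w$ is the substitution $t\mapsto1/(qy^2t)$, and it gives $\deg_0\mathbb H\le0$.

Put $\tilde g=\sum g_v$. The factor $J$ becomes a polynomial in $yt$ of degree $2\tilde g$ with constant term 1. So $\deg_2(\mathbb H/J)\le0$ and $\deg_0(\mathbb H/J)\le-2\tilde g$. Averaging gives $\deg_1(\mathbb H/J)\le-\tilde g$, and $\deg_1J=0$. ∎

## 7. Verdier duality for chains

Let $S=\operatorname{Tot}(L)$. For $b\in A_n$, let $\mathcal C_{n,\chi}(b)$ be the coefficient of $x^{D_b}t^\chi$ in $\mathcal C$. This is the trace function of a class in $K(A_n)$.

**Proposition 7.1.** $\mathbf D\,\mathcal C_{n,\chi}=q^{-\chi-n\kappa}\,\mathcal C_{n,\chi}$.

The spaces of chains are singular. We realize them as the fixed locus in a critical locus that is proper over $A_n$.

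### 7.1. A critical locus

Work over a sufficiently large quasi-compact open substack of the stack of bundles $\mathcal E$ on $C$ of rank $n$ and Euler characteristic $\chi$. Put $\mathcal V=(\mathcal End\,\mathcal E\otimes L)\oplus\mathcal E$. For a large effective divisor $\Delta$ on $C$, the complex $R\Gamma(\mathcal V)$ is represented by a map of vector bundles
$$\delta\colon V^0=H^0(\mathcal V(\Delta))\longrightarrow V^1=H^0(\mathcal V(\Delta)|_\Delta).$$
Let $U$ be the total space of $V^0\oplus(V^1)^*$, with the function $W(a,\xi)=\langle\xi,\delta a\rangle$. It is smooth, of dimension $n^2\deg L+\chi+2r$, where $r=\operatorname{rk}V^1$. The group $\mathbb G_m$ scales $\xi$, and $W$ has weight one.

At a critical point, $a=(\theta,s)$ lies in $H^0(\mathcal V)$. By Serre duality, $\xi$ is a pair
$$\phi\colon\mathcal E\to\mathcal E\otimes K_CL^{-1},\qquad e\colon\mathcal E\to K_C.$$
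Varying $\mathcal E$ gives the last equation, $[\theta,\phi]+se=0$. Since $\deg K_CL^{-1}<0$, the map $\phi$ is nilpotent.

Let $Q$ be the open part of the critical locus where $s$ generically generates $\mathcal E$ under $\theta$ and $\phi$. Such bundles form a bounded family, which we include in our substack. Two matrices whose commutator has rank at most one are simultaneously triangularizable. So $ef(\theta,\phi)s=-\operatorname{tr}(f(\theta,\phi)[\theta,\phi])=0$ for every word $f$. Hence $e=0$ and $[\theta,\phi]=0$ on $Q$.

The stabilizer of a point of $U$ is open in an affine subspace of $\operatorname{End}\mathcal E$, so having trivial stabilizer is an open condition. It holds on $Q$. We shrink $U$ equivariantly so that it is an algebraic space with critical locus exactly $Q$.

**The map $p\colon Q\to A_n$ is proper.** Take a point of $Q$ over the fraction field of a discrete valuation ring $O$, such that the characteristic polynomial of $\theta$ is integral. At the generic point of the closed fiber of $C_O$, any extension must be the lattice generated by $s$ under $\theta$ and $\phi$. This lattice is finitely generated, by Cayley–Hamilton. Together with the generic fiber it determines a unique vector bundle on the regular surface $C_O$. The maps $\theta,\phi,s$ extend to it.

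### 7.2. Localization

Let $i\colon U_0=W^{-1}(0)\to U$, and let $\mathcal A=\overline{\mathbb Q}_\ell$. In Section 9 we will use another equivariant complex $\mathcal A$ with $\mathbf D[\mathcal A]=q^{-\dim U}[\mathcal A]$. Put
$$\mathfrak m=[i^!\mathcal A]-q\,[i^*\mathcal A].$$
This class vanishes where $W$ is smooth, so it is supported on $Q$. It satisfies
$$\mathbf D\mathfrak m=-q^{-\dim U-1}\mathfrak m.\tag{7.1}$$

For a fixed point $x\in U(k)$, let $U_x^+$ be its attracting space. This is an affine space, modeled on the positive-weight part of $T_xU$.

Braden's theorem [Br, Ri] states that for an equivariant complex, $*$-restriction to the attractor followed by $!$-pushforward to the fixed locus agrees with $!$-restriction to the repeller followed by $*$-pushforward. Apply it to $Rj_*j^*\mathcal A$, where $j$ is the inclusion of $U\setminus U_0$. The repeller lies in $U_0$, because $W$ has weight one. So the result is zero.

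It follows that $i_*i^!\mathcal A$ and $\mathcal A$ have the same sum of traces over $U_x^+(k)$. Therefore
$$\sum_{U_x^+(k)}\mathfrak m=\sum_{U_x^+(k)}\mathcal A-q\sum_{(U_x^+\cap U_0)(k)}\mathcal A.\tag{7.2}$$
On $U_x^+$, a function of weight one is a linear form in the coordinates of weight one. If $x\in Q$, then $dW_x=0$, so $W$ vanishes on $U_x^+$. In that case (7.2) equals $(1-q)q^{\dim U_x^+}$.

A fixed point of $Q$ is a grading $\mathcal E=\bigoplus_{j\ge0}\mathcal E_j$ preserved by $\theta$, with $s\in H^0(\mathcal E_0)$ and $\phi$ of degree one. Since $K_S$ is the pullback of $K_CL^{-1}$, this is exactly a chain, with $F_j$ the spectral sheaf of $\mathcal E_j$.

At such a point, $H^*(\mathcal E_j)$ has weight $-j$, and $\mathcal Hom(\mathcal E_i,\mathcal E_j)$ has weight $i-j$. A weight $c$ in $V^1$ gives the weight $1-c$ in the $\xi$ direction. Counting positive weights, we find
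$$\dim U_x^+=r+\sum_{i>j}\big(\chi(\mathcal E_i,\mathcal E_j\otimes L)-\chi(\mathcal E_i,\mathcal E_j)\big)=r+\sum_{i>j}\beta_i\cdot\beta_j.$$

By properness, every point of $p^{-1}(b)(k)$ flows to a unique fixed point of the same fiber. Also
$$\sum_j(1-p_a(\beta_j))=1-g_n+\sum_{i>j}\beta_i\cdot\beta_j.$$
Summing (7.2) over the fixed points gives
$$p_!\mathfrak m=(1-q)\,q^{r+g_n-1}\,\mathcal C_{n,\chi}.\tag{7.3}$$
Now $\mathbf D$ commutes with $p_!$, and $1-q$ is not a zero divisor on trace functions. Since $2g_n-2=n^2\deg L-n\kappa$, equations (7.1) and (7.3) prove Proposition 7.1. ∎

## 8. Proof in the meromorphic case

**Lemma 8.1.** *Let $F=\sum F_it^i\in K(A_n)[t^{\pm1}]$. Suppose that*

1. *$\mathbf DF_i=q^{-i-\dim A_n}F_i$ for all $i$;*
2. *on a dense open subset of each irreducible $Z\subset A_n$, the class $F_i$ has weights at most $i+\operatorname{codim}Z$;*
3. *$F(1)=0$.*

*Then $F=0$.*

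*Proof.* Otherwise, let $Z$ be a component of the support of $F$. On a smooth dense open subset of $Z$, the $F_i$ are virtual local systems. By (1), the weights of $F_i$ there are symmetric about $i+\operatorname{codim}Z$. By (2), $F_i$ is then pure of that weight. These weights are different for different $i$, so (3) forces every $F_i$ to vanish on this open set. This is a contradiction. ∎

*Proof of Theorem 2.1.* Put $\Pi=\sum(-t)^i[P_i]$. It satisfies (1) by Poincaré duality and the relative hard Lefschetz theorem. It satisfies (2) because $P_i$ is pure of weight $i$ and $P_i[\dim A_n]$ is perverse [BBD].

Using the operations of Section 3.2, define
$$\Phi=(-1)^{n\kappa}(qt)^{g_n-1}(1-t)(1-qt)\Big(\operatorname{Log}\sum_{n',\chi}(-1)^{n'\kappa}\mathcal C_{n',\chi}t^\chi\Big)_n,$$
where the subscript denotes the component in $K(A_n)((t))$. By (3.4), Proposition 5.1 and Lemma 5.3, the trace of $\Phi$ at any point is the right side of (2.1), over any finite extension of $k$.

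By Proposition 6.1 these traces are Laurent polynomials. Their degrees are uniformly bounded below, and hence also above, by the symmetry $z\leftrightarrow w$. So $\Phi$ is a Laurent polynomial.

The map $Ft^i\mapsto q^{i+n'\kappa}(\mathbf DF)t^i$, for $F\in K(A_{n'})$, respects products and Adams operations. By Proposition 7.1 it fixes the series inside $\operatorname{Log}$, and therefore also its $\operatorname{Log}$. It exchanges $t$ and $qt$. Since $\dim A_n=g_n-1+n\kappa$, it follows that $\Phi$ satisfies (1).

By Lemma 6.2, at every point $b$ the parts of $\Phi_i$ of weight greater than $i+g_n-\tilde g(b)$ have trace zero. Lemma 3.2 and Chebotarev's theorem then give (2) for $\Phi$.

Finally, Lemma 4.3 and the spectral correspondence show that the trace of $\Phi(1)$ at $b$ is the number of points of $h^{-1}(b)$. So $\Phi(1)=\Pi(1)$. Apply Lemma 8.1 to $\Phi-\Pi$. ∎

## 9. Proof in the canonical case

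For $L=K_C$ the field $\phi$ need not be nilpotent, and $Q\to A_n$ is not proper. We instead choose $o\in C(k)$, put $L=K_C(o)$, and repeat the argument with coefficients that force the residue of $\theta$ to be semisimple. The symbols $M,A_n,g_n$ refer to this $L$, so $\kappa=1$. A superscript $K$ marks the objects for $K_C$.

### 9.1. The coefficient sheaf

Let $\mathcal A$ be the sign summand of the Grothendieck–Springer sheaf on $\mathfrak{gl}_n$, placed in degree zero generically. It is pure of weight zero, and $\mathcal A[n^2]$ is perverse and self-dual up to Tate twist.

Its trace function is the Steinberg function [Sp], which vanishes off the semisimple elements. On a semisimple class $O$ with geometric eigenvalue multiplicities $m_a$, its value is
$$\operatorname{sgn}(O)\,q^{\sum_a\binom{m_a}2}.$$
Here $\operatorname{sgn}(O)=\eta_1((m_a))$ in the notation of Section 5.4. We pull $\mathcal A$ back along $\operatorname{Res}_o\theta$ and keep the same name.

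The residue map $M\to[\mathfrak{sl}_n/PGL_n]$ is smooth. Indeed, by Serre duality the obstructions to prescribing a deformation of the residue are dual to $\operatorname{End}(\mathcal E,\theta)=k$, and this one obstruction is the trace.

So $\mathcal A[\dim M]$ is pure and perverse on $M$. Define $P_i^\sharp$ and $\Pi^\sharp$ from $Rh_*\mathcal A$ as before. Then $\Pi^\sharp$ satisfies conditions (1) and (2) of Lemma 8.1.

For $b\in A_n$, let $O$ be the semisimple class with the residue eigenvalues prescribed by $b$. Blow up these eigenvalues on the fiber of $\operatorname{Tot}(L)$ over $o$, and remove the strict transform of that fiber. The resulting surface $S_O$ is affine over $C$ and has trivial canonical bundle.

Near $o$, this surface is obtained by adjoining the minimal polynomial of $O$ divided by a local parameter. So Higgs bundles over $b$ with semisimple residue are the pure sheaves on $S_O$ with cycle
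$$D'_b=\pi^*D_b-\sum_am_aE_a,\qquad p_a(D_b')=g_n-\sum_a\tbinom{m_a}2.$$
If the strict transform of $D_b$ meets the removed fiber, there are no such bundles, and the counts below are zero.

### 9.2. Duality with coefficients

Let $\mathcal C^\sharp_{n,\chi}(b)$ be $\operatorname{sgn}(O)$ times the coefficient of $x^{D_b'}t^\chi$ in the chain series of $S_O$.

**Proposition 9.1.** $\mathbf D\,\mathcal C^\sharp_{n,\chi}=q^{-\chi-n}\,\mathcal C^\sharp_{n,\chi}$.

*Proof.* Take $U$ as in Section 7.1 before shrinking, with $o\notin\Delta$. The residue map $U\to[\mathfrak{gl}_n/GL_n]$ is smooth. Let $\tilde U\to U$ parametrize complete flags in $\mathcal E_o$ preserved by the residue. Then $\tilde U$ is smooth, and $\mathcal A$ is a summand of the direct image of its constant sheaf. So the natural map $i^*\mathcal A(-1)[-2]\to i^!\mathcal A$ is an isomorphism outside the image $\Sigma$ of the critical locus of $W$ on $\tilde U$.

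That critical locus is described as in Section 7.1, with one change. Now $\phi\in\operatorname{End}\mathcal E$, and $\phi(o)$ is strictly triangular for the flag. The characteristic polynomial of $\phi$ is constant, so $\phi$ is again nilpotent. At the image point in $U$ we have $dW=\pm\operatorname{tr}(\phi(o)\,d\operatorname{Res}\theta)$, and $\phi(o)$ commutes with the residue.

Let $Q\subset\Sigma$ be the locus where $s$ generically generates, and shrink $U$ as before. The same lattice argument shows that $Q$ is proper over $A_n$. The class $\mathfrak m$ is supported on $Q$, and (7.1) and (7.2) hold.

Let $x\in Q(k)$ be a fixed point over $b$. On $U_x^+$ the residue has constant characteristic polynomial. So the trace of $\mathcal A$ is supported on the intersection with the smooth closed subspace $U^O=\{\operatorname{Res}\theta\in O\}$, and it is constant there. This intersection is empty unless $x\in U^O$.

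The fixed points of $Q$ in $U^O$ are exactly the chains on $S_O$; the required flag exists because $\phi(o)$ and the residue commute. At such a point $dW$ vanishes on $T_xU^O$. So $W$ vanishes on the attracting space of $x$ in $U^O$.

The normal space to $U^O$ is the centralizer of the residue. Let $m_{a,j}$ be the multiplicity of the eigenvalue $a$ on $\mathcal E_j$, and let $\beta'_j$ be the cycles on $S_O$. The attracting space then has dimension
$$r+\sum_{i>j}\Big(\beta_i\cdot\beta_j-\sum_am_{a,i}m_{a,j}\Big)=r+\sum_{i>j}\beta'_i\cdot\beta_j'.$$
Multiplying by the Steinberg value, we obtain (7.3) with $\mathcal C^\sharp$ in place of $\mathcal C$. This description by fixed points also shows that $\mathcal C^\sharp_{n,\chi}\in K(A_n)$. We conclude as before. ∎

### 9.3. Proof of Theorem 2.2

On $S_O$, the rule $\operatorname{sgn}$ is equivalent to the one induced by the orbit rule. Indeed, let $\gamma$ be a divisor over a quadratic extension, with residue multiplicities $m_a$. Then
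$$(\gamma-\sigma\gamma)^2=-\sum_a(m_a-m_{\sigma a})^2,$$
so the two signs given by (5.4) cancel.

Put
$$\Phi^\sharp=(qt)^{g_n-1}(1-t)(1-qt)\Big(\operatorname{Log}\sum_{n',\chi}\mathcal C^\sharp_{n',\chi}t^\chi\Big)_n.$$
By Proposition 5.1, its trace at $b$ is $\operatorname{sgn}(O)(qt)^{g_n}\mathbb H_\Gamma$, for any resolution graph $\Gamma$ of $D_b'\subset S_O$.

The argument of Section 8 now applies. Proposition 9.1 gives condition (1) for $\Phi^\sharp$. Lemmas 6.2 and 3.2 give condition (2). Lemma 4.3 on $S_O$ gives $\Phi^\sharp(1)=\Pi^\sharp(1)$. Therefore
$$\Pi^\sharp=\Phi^\sharp.\tag{9.1}$$

It remains to compare the two perverse filtrations. Let $A^0\subset A_n$ be the locus where all residue eigenvalues vanish. It has codimension $n-1$ and dimension $g_n$.

Let $\tilde M\to M$ parametrize flags preserved by the residue. The ordered eigenvalues define a smooth map from $\tilde M$ to the Cartan subalgebra $\mathfrak t$ of $\mathfrak{sl}_n$. Hence the proper direct image of $\overline{\mathbb Q}_\ell$ on $A_n\times\mathfrak t$ is locally acyclic over $\mathfrak t$. Its perverse cohomology sheaves are geometrically direct summands, so they are locally acyclic too. Their restrictions to $A_n\times\{0\}$, shifted by $1-n$, are therefore perverse.

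The supports of these sheaves are finite over $A_n$, and over $A^0$ they lie in $A^0\times\{0\}$. Pushing forward to $A_n$ and taking the sign summand shows that $P_i^\sharp|_{A^0}[g_n]$ is perverse.

Put $\nu=\binom n2$. On the nilpotent cone, $\mathcal A$ is the complex $\overline{\mathbb Q}_\ell(-\nu)[-2\nu]$ supported at the origin. Hence
$$Rh_*\mathcal A|_{A^0}=Rh^K_*\overline{\mathbb Q}_\ell(-\nu)[-2\nu].$$
Since $g_n=g_n^K+\nu=\dim A_n^K+\nu$, comparing perverse cohomology sheaves gives
$$P^\sharp_{i+\nu}|_{A^0}=P_i^K(-\nu)[-\nu].$$
So $\Pi_b^\sharp=(qt)^\nu\,\Pi_b^K$ for $b\in A_n^K$. For such $b$ we have $O=\{0\}$, $S_O=\operatorname{Tot}(K_C)$ and $\operatorname{sgn}(O)=1$. Dividing (9.1) by $(qt)^\nu$ proves Theorem 2.2. ∎
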